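\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\AV}{\mathrm{AV}}

\begin{document}

\title[A local-global principle for rank]{Automorphic periods associated to nilpotent orbits: a local-global principle for the rank}
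\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a cuspidal automorphic representation has a non-zero Fourier coefficient associated to a nilpotent orbit, then that orbit is bounded by the wave-front set of every local component. For special orthogonal groups, we prove the converse as far as the rank of the orbit is concerned: the largest rank which occurs globally is the minimum of the local ranks. There is no restriction on the number field, the quadratic space or the Arthur parameter. The proof relies on Arthur's classification, for split odd orthogonal groups only.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Fourier coefficients of an automorphic representation $\pi$ are indexed by nilpotent orbits, and many constructions in the subject depend on knowing that one of them is non-zero. The theta correspondence carries such knowledge from one group to another, by the theorem of Gomez and Zhu \cite{GZ} in the local setting and that of Wang \cite{W} in the global setting. A transfer theorem, however, needs a non-zero coefficient to start from.

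It is comparatively easy to show that a coefficient vanishes, because an orbit which occurs for $\pi$ is bounded by the wave-front set of each local component $\pi_v$. The basic question is then how much of what is allowed at every place really occurs globally. One cannot expect that all of it does: on a metaplectic group, for example, the Whittaker coefficient is governed by a central $L$-value \cite{LM}.

In this paper we answer the question for the first invariant of a nilpotent orbit, its rank. Let $V$ be any quadratic space of dimension $n\ge 3$ over any number field. A nilpotent element of $\mf{so}(V)$ whose partition has $r$ parts has rank $n-r$ as an endomorphism of $V$. Write $\rk(\pi)$ for the largest rank of an orbit giving a non-zero Fourier coefficient of $\pi$, and $\rk(\pi_v)$ for the largest rank in the wave-front set of $\pi_v$. We prove, for every irreducible cuspidal automorphic representation $\pi$ of $\SO(V)$, that
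\begin{equation}\label{Main}
\rk(\pi)=\min_v\ \rk(\pi_v).
\end{equation}
The precise statement is Theorem \ref{MainTheorem}. Thus, if every $\pi_v$ has an orbit with at most $r$ parts, then so does $\pi$. That orbit has a part of size at least $n/r$, and has codimension at most $rn/2$ in the nilpotent cone. If moreover one local wave-front set has the rectangular partition $[a^r]$, then the global wave-front set is exactly $[a^r]$.

The idea is to restrict $\pi$, in the spirit of Burger and Sarnak \cite{BuS}, to a split subgroup $H=\SO_{2l+1}$, where $2l$ is the right side of \eqref{Main}. From the local ranks we construct vectors in $\pi_v$ which can only see generic representations of $H$. Strong approximation shows that the resulting cusp form has a non-zero restriction, after a translation which preserves this property. On $H$, locally generic cusp forms are globally generic, and a Fourier expansion carries this information back to $\SO(V)$.

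Section \ref{sec:Notation} collects the notation and the results we quote. The local vectors are constructed in Section \ref{sec:Local}, the global argument occupies Section \ref{sec:Global}, and Section \ref{sec:Examples} contains examples.

The closest earlier results that we know of are the following.
\begin{itemize}
\item Howe \cite{Ho} and Li \cite{Li} compared local and global ranks defined through abelian unipotent subgroups; see \cite{KS,BS} for extensions. In an orthogonal group these theories only see orbits with parts of size at most $3$.
\item At the other extreme, a cuspidal representation of split $\SO_{2l+1}$ which is generic at every place is globally generic, by the work of Arthur \cite{A} and of Ginzburg, Rallis and Soudry \cite{GRS2}. This is the case $r=1$ of \eqref{Main}, and it is our main global input.
\item The maximal orbits of a cuspidal representation have anisotropic reductive stabilisers \cite{GRS1,GGS2}. Over a totally imaginary field this gives a part of size at least $\sqrt n-1$, however large the local components are.
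\item The upper bound in Jiang's conjecture \cite{Ji} goes in the opposite direction to our result. For recent progress on its local form, see \cite{AC}.
\end{itemize}

We note two limitations. Formula \eqref{Main} does not determine the whole wave-front set in general, and we do not prove its analogue for other classical groups. Also, our use of \cite{A} is subject to the same hypothesis as that book, which by \cite{AGIKMS} is reduced to the twisted weighted fundamental lemma.

\section{Notation and preliminaries}\label{sec:Notation}

Throughout, $k$ is a number field, $\A$ is its adele ring, $\psi$ is a non-trivial character of $k\backslash\A$, and $[R]=R(k)\backslash R(\A)$ for a $k$-group $R$.

\subsection{Orthogonal groups}
Let $(V,\langle\,,\rangle)$ be a non-degenerate quadratic space over $k$ of dimension $n\ge3$, and let $G=\SO(V)$. Identify $\g$ with $\Lambda^2V$ by $(a\wedge b)x=\langle b,x\rangle a-\langle a,x\rangle b$. The form $\kappa(e,x)=\frac12\mathrm{Tr}(ex)$ identifies $\g$ with its dual, and
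\[ \kappa(e,a\wedge b)=\langle ea,b\rangle. \]
If $R$ is a unipotent subgroup and $\kappa(e,[\mf r,\mf r])=0$, then $\chi_e(\exp x)=\psi(\kappa(e,x))$ is a character of $R$, over $\A$ or over a completion $k_v$.

To an isotropic subspace $Y$ we attach the groups
\[ Z_Y\subset U_Y\subset Q_Y,\quad\text{with Lie algebras}\quad Y\wedge Y\subset Y\wedge Y^\perp\subset Y\wedge V. \]
Here $U_Y$ is the unipotent radical of the stabiliser of $Y$, and $Q_Y\cong\GL(Y)\ltimes U_Y$ is the part of that stabiliser which acts trivially on $Y^\perp/Y$. If $Y\subset Y'$, then $Q_Y\subset Q_{Y'}$.

\subsection{Fourier coefficients and ranks}\label{Ranks}
Let $\pi\cong\otimes_v\pi_v$ be an irreducible cuspidal automorphic representation of $G$, realised on a space of smooth cusp forms. For nilpotent $f\in\g(k)$, grade $\g$ by an $\mf{sl}_2$-triple in which $f$ has weight $-2$, put $U^+=\exp\g_{\ge2}$, and define
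\[ \mc F_f(\varphi)=\int_{[U^+]}\varphi(u)\overline{\chi_f(u)}\,du,\qquad\varphi\in\pi. \]
Let $\rk(\pi)$ be the largest rank of an $f$ for which $\mc F_f\ne0$ on $\pi$. All ranks are even, since $f$ is skew.

For finite $v$, let $\mc N(\pi_v)\subset\g(k_v)$ be the union of the nilpotent orbits occurring in the local character expansion of $\pi_v$. For archimedean $v$, let $\mc N(\pi_v)$ be the set of points of $\g(k_v)$ in the associated variety of the annihilator of $\pi_v$; this variety is the Zariski closure of the wave-front set. In both cases, $\rk(\pi_v)$ is the largest rank of an element of $\mc N(\pi_v)$.

By an \emph{even grading} for $f$ we mean a decomposition $V=\bigoplus_jV_{2j}$ in which $V_i\perp V_j$ unless $i+j=0$, and $fV_i\subset V_{i-2}$. It induces a grading of $\g$, and $\chi_f$ is a character of $R=\exp\g_{\ge2}$. We shall use three known facts.
\begin{enumerate}
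\item[(F1)] If $\mc F_f\neq0$ on $\pi$, then $f$ lies in the Zariski closure of $\mc N(\pi_v)$ for all $v$ \cite{MW,Var,Mat}. In particular $\rk(\pi)\le\rk(\pi_v)$.
\item[(F2)] If $v$ is finite and $f$ lies in a maximal orbit of $\mc N(\pi_v)$, then the space of coinvariants $(\pi_v)_{R,\chi_f}$ is non-zero for every even grading for $f$ \cite{MW,Var}.
\item[(F3)] If $\int_{[R]}\varphi\,\overline{\chi_f}\neq0$ for some $\varphi\in\pi$ and some even grading for $f$, then $\mc F_f\ne0$ on $\pi$ \cite[Theorem C]{GGS1}.
\end{enumerate}

\subsection{Chains}\label{Chains}
Here the base field is $k$ or $k_v$.

\begin{definition}
A \emph{chain} is a pair $(Y,e)$, where $Y$ is an isotropic subspace and $e\in\g$, such that $eY\subset Y^\perp$ and $Y$ contains no non-zero $e$-stable subspace.
\end{definition}

Given a chain, put $Y_{-1}=Y^\perp$ and $Y_0=Y$, and define successively
\[ A_i:Y_i\longrightarrow Y_{i-1}/Y_i\quad\text{(induced by $e$)},\qquad Y_{i+1}=\ker A_i. \]
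The $Y_i$ decrease strictly until they reach $0$. Let $R_{-1}=Z_Y$, and for $i\geq 0$ let $R_i$ be the unipotent radical of the stabiliser of the flag $Y_0\supset\dots\supset Y_i$. Its Lie algebra is $\sum_{0\le j\le i}Y_j\wedge Y_j^\perp$. Write $R(Y,e)$ for the largest of the $R_i$.

Since $e$ moves the flag by one step, $\chi_e$ is a character of $R(Y,e)$. It does not change when we add to $e$ an element preserving every $Y_i$. The characters of the vector group $R_i/R_{i-1}$ are indexed by $\Hom(Y_i,Y_{i-1}/Y_i)$, and $\chi_e|_{R_i}$ is given by $A_0,\dots,A_i$. Finally, the stabiliser of $A_i$ in $\GL(Y_i)$ is
\begin{equation}\label{Stab}
\GL(Y_{i+1})\ltimes\Hom(Y_i/Y_{i+1},Y_{i+1}),
\end{equation}
whose second factor is $R_{i+1}/R_i$.

\begin{lem}\label{ChainLemma}
\textup{(i)} A nilpotent $f$ of rank $2l$ has an even grading such that $(V_{>0},f)$ is a chain, $\dim V_{>0}=l$, and $R(V_{>0},f)=\exp\g_{\ge2}$.

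\textup{(ii)} For a chain $(Y,e)$ with $\dim Y=l$, there are a nilpotent $f$ of rank $2l$ and an even grading for $f$ such that $R(Y,e)=\exp\g_{\ge2}$ and $\chi_e=\chi_f$ on this group.
\end{lem}

\begin{proof}
(i) Start from the grading given by an $\mf{sl}_2$-triple. The multiplicity space of the Jordan blocks of a given even size is symplectic. Write it as a sum of two Lagrangians, and shift the weights by $1$ on the first and by $-1$ on the second. All weights are now even, and each Jordan block has exactly one basis vector of weight $0$. So $\dim V_0=n-2l$, and $f$ is injective on $Y=V_{>0}$. It follows that $(Y,f)$ is a chain with $Y_i=V_{>2i}$.

(ii) Choose a grading, compatible with the form, for which $Y_i=V_{>2i}$ for $i\geq 0$. The $A_i$ induce injections $V_{2i+2}\to V_{2i}$, which extend uniquely to a skew map $f$ of degree $-2$. It maps $V_{>0}$ injectively into $V_{\ge0}$, and hence, by duality, maps $V_{\le0}$ onto $V_{<0}$. So its rank is $2l$.
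\end{proof}

\subsection{A split subgroup}\label{Subgroup}
Suppose $l\ge1$, $2l<n$, and $V$ contains an isotropic subspace $X$ of dimension $l$. Choose a basis $x_1,\dots,x_l$ of $X$, and a dual isotropic subspace $X^*$ with dual basis $x_1^*,\dots,x_l^*$. Choose also an orthogonal basis $z,u_1,\dots,u_c$ of $V_X=(X\oplus X^*)^\perp$. For $0\le m\le l$, put
\[ W_m=\mathrm{span}(z,x_i,x_i^*: i\le m),\quad H_m=\SO(W_m),\quad X_m=\mathrm{span}(x_i:i>m), \]
and write $W=W_l$ and $H=H_l$. The group $H_m$ is the split $\SO_{2m+1}$. It is adjoint, so genericity of its representations does not depend on a Whittaker datum.

Let $U_m=U_{X_m}\cap H$. This is the unipotent radical of a parabolic subgroup of $H$ with Levi factor $\GL(X_m)\times H_m$. The $U_m$ generate a maximal unipotent subgroup $N$ of $H$, and
\begin{equation}\label{Inclusions}
N\subset Q_X,\qquad Z_X\subset U_m\,(Z_X\cap H_m),\qquad U_{m'}\subset U_m\,(U_{m'}\cap H_m)\quad(m'\le m).
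\end{equation}

\subsection{Generic cusp forms on $H_m$}
Call an irreducible representation $\sigma$ of $H_m(k_v)$ \emph{standard} if it is a full induced representation $\Ind(\rho\otimes\sigma_0)$, where $\rho$ is an irreducible generic representation of $\GL_{m-m'}$ and $\sigma_0$ is an irreducible tempered representation of $H_{m'}$. Such a $\sigma$ is generic if $\sigma_0$ is, which is always so when $k_v=\C$. When $k_v=\R$, we may take $\sigma_0$ to be a discrete series or a limit of discrete series \cite{KZ}.

\begin{thm}\label{Arthur}
Let $\sigma$ be an irreducible subrepresentation of $L^2_{\mathrm{cusp}}([H_m])$, and suppose that $\sigma_v$ is generic for at least one finite $v$. Then
\begin{enumerate}
\item[(i)] every $\sigma_v$ is standard;
\item[(ii)] if every $\sigma_v$ is generic, then $\sigma$ has a non-zero Whittaker coefficient.
\end{enumerate}
\end{thm}

This is a combination of known results. A $p$-adic Arthur packet of $H_m$ with a generic member has a generic parameter \cite{HLL}, so the global parameter of $\sigma$ is generic. Its localisations are almost tempered, and the corresponding standard modules are irreducible \cite[\S5]{GI}. This gives (i). Each of the local packets has exactly one generic member \cite{At,Kos,V1}. The tensor product of these members has a globally generic cuspidal realisation, by \cite{GRS2} and \cite[Proposition 8.3.2]{A}. It has multiplicity one by \cite[Theorem 1.5.2]{A}. This gives (ii).

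\section{Key local computation}\label{sec:Local}

Keep the notation of Section \ref{Subgroup}. In this section we fix a place $v$, put $F=k_v$, and identify groups with their $F$-points.

If $F=\R$, choose an orthogonal decomposition $V=V^+\oplus V^-$ into definite subspaces which is compatible with the planes $\mathrm{span}(x_i,x_i^*)$ and with the lines spanned by $z,u_1,\dots,u_c$. Let $K\subset G$ be its stabiliser, so that $K\cap H_m$ is maximal compact in $H_m$. In this case $\pi_v$ denotes the Harish-Chandra module, and an $H$-map means an $(\h,K\cap H)$-map.

For an irreducible smooth representation $\sigma$ of $H_m$, let $\mc C(\sigma)$ be the space of smooth functions $\Phi:H\to\sigma$ such that
\[ \Phi(uh_0h)=\sigma(h_0)\Phi(h),\qquad u\in U_m,\ h_0\in H_m. \]
The group $H$ acts on it by right translation.

\begin{definition}
A vector $\varphi\in\pi_v$ \emph{forces genericity} if the following holds for all $m$. Whenever $\sigma$ is a standard representation of $H_m$ and $T:\pi_v\to\mc C(\sigma)$ is an $H$-map with $T\varphi\neq0$, the representation $\sigma$ is generic.
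\end{definition}

At a complex place every vector has this property. At the other places we shall use the following reduction. If $\sigma=\Ind(\rho\otimes\sigma_0)$ and $T\varphi\ne0$, then
\begin{equation}\label{Reduce}
\text{there is an $H$-map } T':\pi_v\to\mc C(\sigma_0)\text{ with }T'\varphi\ne0.
\end{equation}
Indeed, compose $T$ with evaluation at $1\in H_m$ and with a suitable continuous functional on $\rho$, and use the last inclusion in \eqref{Inclusions}.

\subsection{Finite places}
Suppose $v$ is finite and $\rk(\pi_v)\ge2l$. The first three steps show that $\pi_v$ has a Whittaker functional as a representation of $H$.

\medskip
\noindent\underline{Step 1:} Let $(Y,e)$ be a chain, put $R=R(Y,e)$, and suppose $(\pi_v)_{R,\chi_e}\ne0$. We claim that
\begin{equation}\label{Move}
(\pi_v)_{N',\chi'}\neq0
\end{equation}
for any unipotent algebraic subgroup $N'\subset Q_Y$ and any smooth character $\chi'$ of $N'$ which agrees with $\chi_e$ on $N'\cap R$.

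Split the flag $(Y_i)$, and put $Q_i=\GL(Y_i)\ltimes R_i$ and $M_i=(\pi_v)_{R_i,\chi_e}$. Then $Q_0=Q_Y$, the last $Q_i$ is $R$, and $Q_i$ acts on $M_{i-1}$. As in \cite[\S5]{BZ}, view $M_{i-1}$ as an equivariant sheaf on $\Hom(Y_i,Y_{i-1}/Y_i)$, the dual of $R_i/R_{i-1}$. Its stalk at $A_i$ is $M_i$. The orbit of $A_i$ is locally closed, with stabiliser $Q_{i+1}$ by \eqref{Stab}. So $\ind_{Q_{i+1}}^{Q_i}M_i$ is a subquotient of $M_{i-1}$. By induction in stages, $\ind_R^{Q_Y}\chi_e$ is a subquotient of $\pi_v|_{Q_Y}$.

The set $RN'$ is closed in $Q_Y$, being an orbit of a unipotent group on an affine variety. Therefore
\[ \Phi\longmapsto\int_{(N'\cap R)\backslash N'}\Phi(x)\chi'(x)^{-1}\,dx \]
is a well-defined non-zero $(N',\chi')$-equivariant functional on $\ind_R^{Q_Y}\chi_e$. Since twisted coinvariants are exact, \eqref{Move} follows.

\medskip
\noindent\underline{Step 2:} Take $f$ of rank $\rk(\pi_v)$ in a maximal orbit of $\mc N(\pi_v)$. By Lemma \ref{ChainLemma}(i) and (F2), there is a chain $(Y,f)$ with $\dim Y\ge l$ for which the coinvariants of $\pi_v$ are non-zero. Since $2l<n$, the group $G$ is transitive on isotropic subspaces of dimension $l$, so we may assume $X\subset Y$. Then $(X,f)$ is also a chain, and $R(X,f)\subset Q_X\subset Q_Y$. Step 1 gives
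\[ (\pi_v)_{R(X,f),\chi_f}\ne0. \]

\noindent\underline{Step 3:} We now join the Jordan strings of $f$ in $X$ into a single string. This is the device used for Heymann's lemma in control theory \cite{He}.

Let $X=Y_0\supset Y_1\supset\cdots$ be the flag of the chain $(X,f)$. Write $f|_X=B+A$ with $B:X\to X$ and $A:X\to V_X$, so that $\ker A=Y_1$. The maps $Y_i/Y_{i+1}\to Y_{i-1}/Y_i$ are injective. Starting from the last non-zero $Y_i$, we can therefore build a basis
\[ y_{a,j}\qquad(1\le a\le t,\ 1\le j\le d_a) \]
of $X$ such that $fy_{a,j}=y_{a,j-1}$ for $j\ge2$, and $Y_i$ is spanned by the $y_{a,j}$ with $j>i$. Define $B':X\to X$ by
\[ B'=B\ \text{ on }Y_1,\qquad B'y_{a,1}=y_{a-1,d_{a-1}}\ \ (a\ge2),\qquad B'y_{1,1}=0. \]
Then $B'$ is regular nilpotent, its kernel is spanned by $y_{1,1}$, and $Ay_{1,1}\ne0$. Choose $e\in\g$ with $e|_X=B'+A$. As $B'-B$ kills $Y_1$, it preserves the flag, so $\chi_e=\chi_f$ on $R(X,f)$.

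The $\SO(V_X)$-orbit of $z$ spans $V_X$. After conjugating $e$ and $f$ by this group, we may thus assume $\langle Ay_{1,1},z\rangle\ne0$. The functionals $x\mapsto\langle AB'^{\,j-1}x,z\rangle$, for $1\le j\le l$, then form a basis of the dual of $X$. After conjugating by $\GL(X)$, we may assume that the dual basis is $x_1,\dots,x_l$. This means that
\[ \kappa(e,x_i\wedge x_j^*)=\delta_{j,i-1},\qquad\kappa(e,x_i\wedge z)=\delta_{i,1},\qquad\kappa(e,x_i\wedge x_j)=0. \]
So $\chi_e$ is a generic character of $N$. Since $N\subset Q_X$, Step 1 gives $(\pi_v)_{N,\chi_e}\ne0$.

\medskip
\noindent\underline{Step 4:} Let $\Gamma=\ind_N^H\chi_e$ be the Gelfand--Graev representation of $H$. Its irreducible quotients are the generic representations. Its Bernstein components are finitely generated, and its Jacquet modules are the Gelfand--Graev representations of the Levi subgroups \cite{BH}. It is also projective \cite[Appendix]{CS}.

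By Step 3, $\pi_v$ has a finitely generated $H$-submodule $M$, lying in one Bernstein component, with $M_{N,\chi_e}\ne0$. As $M$ is a quotient of a finite sum of copies of $\ind_{K'}^H1$ for some compact open $K'$, the space $M_{N,\chi_e}$ is a quotient of a finite sum of copies of the $K'$-invariants in a component of $\Gamma$. It is therefore finitely generated over the Bernstein centre. By Nakayama's lemma, $(M/\mf mM)_{N,\chi_e}\ne0$ for some maximal ideal $\mf m$ of the centre. Since $M/\mf mM$ has finite length, $M$ has a generic irreducible subquotient. By projectivity, there is a non-zero $H$-map $\Gamma\to\pi_v$.

Let $\varphi$ be a non-zero vector in its image. Suppose $\sigma$ is any irreducible representation of $H_m$, and $T:\pi_v\to\mc C(\sigma)$ is an $H$-map with $T\varphi\ne0$. Evaluation at $1$ gives a non-zero $H_m$-map $\Gamma_{U_m}\to\sigma$. As a representation of $H_m$, the source is a direct sum of Gelfand--Graev representations. Hence $\sigma$ is generic, and we have shown:

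\begin{prop}\label{Finite}
If $v$ is finite and $\rk(\pi_v)\ge2l$, then $\pi_v$ contains a non-zero vector which forces genericity. It does so for all irreducible $\sigma$, standard or not.
\end{prop}

\subsection{Real places}
Suppose $F=\R$ and $\rk(\pi_v)\ge2l$. In this subsection Lie algebras are complexified. For a two-sided ideal $I\subset U(\h)$, let $\mc V(I)\subset\h$ be its associated variety. Put
\[ D=\{x\in\h:\ \dim\ker(x|_{W_\C})\ge2\}. \]

\noindent\underline{Step 1:} Let $\delta$ be a non-generic irreducible representation of $H_m$. We construct a two-sided ideal $I_\delta$ which annihilates $\mc C(\delta)$ and satisfies $\mc V(I_\delta)\subset D$. This is the usual estimate for an induced ideal; compare \cite{BB}.

Let $J\subset U(\h_m)$ be the annihilator of $\delta$. By \cite{Kos,V1}, $\mc V(J)$ consists of non-regular nilpotent elements, and these have at least two Jordan blocks on $W_m$. Let $P\subset H(\C)$ be the stabiliser of $X_m$, with Lie algebra $\mf p$. The right ideal $\mf a=(\mf u_m+J)U(\h)$ is stable under $P$. Put
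\[ I_\delta=\bigcap_{g\in H(\C)}\mathrm{Ad}(g)\mf a. \]
This right ideal is $\mathrm{Ad}$-stable, hence two-sided. For $u\in\mf a$ and $\Phi\in\mc C(\delta)$ we have $(u\Phi)(1)=0$. Applying this to the translates of $\Phi$ shows that $I_\delta$ annihilates $\mc C(\delta)$.

The module $\mathrm{gr}(U(\h)/\mf a)$ is a coherent sheaf on $\mf u_m^\perp=\mf p$. It is supported on elements whose $\h_m$-component lies in $\mc V(J)$. Such an element has at least two nilpotent Jordan blocks on a subquotient of $W_\C$, so it lies in $D$.

Now let $\mc A$ be the space of algebraic sections of the homogeneous bundle on $H(\C)/P$ with fibre $U(\h)/\mf a$. It is a filtered right $U(\h)$-module, and the map $u\mapsto(g\mapsto\mathrm{Ad}(g^{-1})u)$ embeds $U(\h)/I_\delta$ in it. The module $\mathrm{gr}\,\mc A$ embeds in the space of sections of the coherent sheaf on $H(\C)\times^P\mf p$ induced by $\mathrm{gr}(U(\h)/\mf a)$. The map $H(\C)\times^P\mf p\to\h$ is proper, so this space is a finitely generated $S(\h)$-module supported in $D$. The associated variety of $\mc A$ therefore lies in $D$, and so does that of its submodule $U(\h)/I_\delta$.

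\medskip
\noindent\underline{Step 2:} Fix a non-zero finite-dimensional $K$-stable subspace $E\subset\pi_v$. We claim that $IE\ne0$ for every two-sided ideal $I\subset U(\h)$ with $\mc V(I)\subset D$.

Suppose $IE=0$, and give $\pi_v$ the good filtration $U_j(\g)E$. For $u\in I$ of degree $d$,
\[ u\,U_j(\g)E=[u,U_j(\g)]E\subset U_{j+d-1}(\g)E. \]
So the symbol of $u$ vanishes on the associated variety $\AV(\pi_v)$ of the Harish-Chandra module; compare \cite[\S3]{Ko}. In other words, the projection $\g\to\h$ maps $\AV(\pi_v)$ into $D$. This projection sends $x$ to its compression $\mathrm{pr}_W\circ x|_W$.

By \cite[Theorem 8.4]{V2}, $\AV(\pi_v)$ meets the dense orbit in the variety of the annihilator of $\pi_v$. So it contains an element $x$ of rank at least $2l$. This element interchanges $V^+_\C$ and $V^-_\C$, and the bilinear form $\langle xa,b\rangle$ on $V^+_\C\times V^-_\C$ has rank at least $l$. The subspaces $W\cap V^\pm$ have dimensions $l$ and $l+1$, in some order. The bilinear form has rank $l$ on a general pair of subspaces of these dimensions, and $K_\C$ is transitive on pairs of non-degenerate subspaces. Replacing $x$ by a $K_\C$-conjugate, we may thus assume that its compression has rank $2l$. The compression is then not in $D$, which proves the claim.

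\medskip
\noindent\underline{Step 3:} Let $\Delta$ be the set of non-generic discrete series and limits of discrete series of the groups $H_m$ which have a $(K\cap H_m)$-type in common with $E$. This set is finite. Put $I=\bigcap_{\delta\in\Delta}I_\delta$. By Steps 1 and 2, we can choose a non-zero $\varphi\in IE$.

Suppose $T\varphi\ne0$, where $T:\pi_v\to\mc C(\sigma)$ is an $H$-map and $\sigma$ is standard but not generic. By \eqref{Reduce}, there is $T':\pi_v\to\mc C(\delta)$ with $T'\varphi\ne0$, where $\delta$ is a non-generic discrete series or limit of discrete series of some $H_m$. In particular $T'E\ne0$. By the Iwasawa decomposition, there is $a\in\GL(X_m)$ such that the map
\[ E\longrightarrow\delta,\qquad\xi\longmapsto(T'\xi)(a) \]
is non-zero. This map is $(K\cap H_m)$-equivariant, so $\delta\in\Delta$. But then $T'\varphi\in I_\delta\,T'E=0$, a contradiction. We have shown:

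\begin{prop}\label{Real}
If $v$ is real and $\rk(\pi_v)\ge2l$, then $\pi_v$ contains a non-zero vector which forces genericity.
\end{prop}

\subsection{Auxiliary places}
The global argument needs some freedom at the unramified places. It is provided by the next proposition. The use of the local Gross--Prasad theorem in its proof follows the theory of newforms in \cite{AOY,Ch}.

\begin{prop}\label{Auxiliary}
Let $v$ be finite, of odd residue characteristic. Let $W'=W\oplus Fu$ be a split quadratic space of dimension $2l+2$, with $u\perp W$, and let $\Lambda'$ be any self-dual lattice in $W'$. Then every $\varphi\in\pi_v$ which is fixed by the stabiliser of $\Lambda'$ in $H$ forces genericity.
\end{prop}

\begin{proof}
By \eqref{Reduce}, it suffices to treat an $H$-map $T:\pi_v\to\mc C(\sigma)$ with $\sigma$ a tempered representation of $H_m$, $m\geq 1$, and $\Phi=T\varphi\ne0$. Translating $\varphi$ and $\Lambda'$ by an element of $H$, we may assume $\xi=\Phi(1)\ne0$.

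Put $Y=X_m$, and take orthogonal complements in $W'$. The isotropic summand $\Lambda'\cap Y$ is a maximal isotropic sublattice of a hyperbolic summand of $\Lambda'$. Let $\Lambda_0$ be the orthogonal complement of the latter. Then $Y^\perp=Y\oplus F\Lambda_0$, and $\Lambda_0$ maps onto a self-dual lattice in the split space $Y^\perp/Y=W_m\oplus Fu$. Let $K'$ be the stabiliser of this lattice in $G'=\SO(W_m\oplus Fu)$.

Given $g\in K'\cap H_m$, let $\tilde g$ act as $g$ on $F\Lambda_0\cong Y^\perp/Y$ and trivially on $(F\Lambda_0)^\perp$. It preserves $\Lambda'$ and fixes $Y$ pointwise. It also fixes both components of $u\in Y\oplus F\Lambda_0$. So $\tilde g\in H$, and in fact $\tilde g\in U_m\,g$. Hence $\xi=\Phi(\tilde g)=\sigma(g)\xi$, and
\[ \int_{H_m}1_{K'}(h)\,(\sigma(h)\xi,\xi)\,dh\ne0. \]

Expand $1_{K'}$ by the spherical Plancherel formula of $G'$. The resulting double integral converges absolutely, since tempered spherical functions are bounded by Harish-Chandra's function and \cite[Proposition 1.1]{II} applies. We obtain a tempered unramified representation $\pi'$ of $G'$ with $\Hom_{H_m}(\pi'\otimes\sigma,\C)\neq0$.

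As $G'$ is split, the parameter of $\pi'$ has the form $\mu\oplus\mu^\vee$ and has trivial determinant. By Waldspurger's theorem \cite{Wa}, the character of the component group attached to $\sigma$ takes the value
\[ \varepsilon\big(\tfrac12,\phi\otimes(\mu\oplus\mu^\vee)\big)=\det(\phi\otimes\mu)(-1)=1 \]
on each symplectic summand $\phi$ of the parameter of $\sigma$. So $\sigma$ is the generic member of its packet.
\end{proof}

\section{Relating the local and global ranks}\label{sec:Global}

The two ranks are linked through the period
\[ \mc P_X(\varphi)=\int_{[Z_X]}\varphi(x)\,dx,\qquad\varphi\in\pi. \]
For $n=5$ and $l=2$, its vanishing is Piatetski-Shapiro's notion of hypercuspidality.

\subsection{From $\mc P_X$ to nilpotent orbits}
Suppose $\mc P_X\neq0$ on $\pi$. We expand in the manner of Piatetski-Shapiro and Shalika, with the notation of Section \ref{Chains} and $Y_0=X$.

Fourier expansion along $[U_X/Z_X]$ gives a map $A_0:X\to X^\perp/X$ whose coefficient over $[R_0]$ is non-zero. Suppose that we have found $Y_0\supset\dots\supset Y_i\ne0$ and $A_0,\dots,A_i$ with a non-zero coefficient over $[R_i]$. If $A_i=0$, then the character is trivial on $U_{Y_i}\subset R_i$, and the coefficient vanishes by cuspidality. Hence $Y_{i+1}=\ker A_i$ is a proper subspace of $Y_i$. By \eqref{Stab}, the vector group $\Hom(Y_i/Y_{i+1},Y_{i+1})$ normalises $R_i$ and fixes its character. Expanding along it, we obtain $A_{i+1}:Y_{i+1}\to Y_i/Y_{i+1}$ with a non-zero coefficient over $[R_{i+1}]$.

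The process stops when $Y_{i+1}=0$. Choose a linear map $X\to X^\perp$ inducing all the $A_i$, and extend it to $e\in\g(k)$. Then $(X,e)$ is a chain, and $\pi$ has a non-zero coefficient for $(R(X,e),\chi_e)$. Lemma \ref{ChainLemma}(ii) and (F3) now give:

\begin{prop}\label{Expansion}
If $\mc P_X\ne0$ on $\pi$, then $\mc F_f\ne0$ on $\pi$ for some nilpotent $f$ of rank $2l$.
\end{prop}

\subsection{Restriction to $H$}
Let $\Lambda\subset V$ be the lattice spanned by the $x_i$, $x_i^*$, $z$ and $u_i$. Let $S$ be a finite set of places, containing the archimedean and dyadic ones, outside of which $\Lambda_v$ is self-dual and $\pi_v$ has a non-zero vector fixed by the stabiliser of $\Lambda_v$.

Put $G_i=\SO(W\oplus ku_i)$ for $1\le i\le c$. Let $\mc Y$ be the set of $y\in G(\A^S)$ with the following two properties:
\begin{itemize}
\item $y_v=1$ for almost all $v$;
\item if $y_v\ne1$, then $y_v\in G_i(k_v)$ for some $i=i(v)$ such that $G_i$ is split over $k_v$.
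\end{itemize}
Each place is allowed to move in only one direction $u_i$, so that Proposition \ref{Auxiliary} will apply there. This is still enough freedom:

\begin{lem}\label{Density}
Let $\varphi$ be a continuous function on $[G]$. If $\varphi(hy)=0$ for all $h\in H(\A)$ and $y\in\mc Y$, then $\varphi=0$.
\end{lem}

\begin{proof}
We may assume $c\geq1$, since otherwise $H=G$. Let $\Omega$ be the set of $g\in G(k_S)$ such that $\varphi(ghy)=0$ for all $h\in H(\A^S)$ and $y\in\mc Y$. It contains $H(k_S)$.

Let $\widetilde G_i=\Spin(W\oplus ku_i)$. Fix $g\in\Omega$, $h\in H(\A^S)$ and $y\in\mc Y$, and choose $w\notin S$ such that $G_i$ is split at $w$ and $y_w=1$. The function $x\mapsto\varphi(xghy)$ on $[\widetilde G_i]$ vanishes on $\widetilde G_i(k_w)$, because for such $x$ we have
\[ xghy=gh\,y',\qquad y'=(h_w^{-1}xh_w)\,y\in\mc Y. \]
By strong approximation it vanishes identically. So $\Omega$ is stable under left multiplication by the image of $\widetilde G_i(k_S)$, for each $i$.

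At each $v\in S$, the group generated by these images contains $\exp(x_1\wedge a)$ and $\exp(x_1^*\wedge a)$ for all $a$ orthogonal to $x_1$ and $x_1^*$. These elements generate the kernel of the spinor norm. The spinor norm is surjective on $H(k_v)$, so $\Omega=G(k_S)$.

For $h\in H(\A)$, the function $x\mapsto\varphi(xh)$ on $[\Spin(V)]$ therefore vanishes on $\Spin(V)(k_S)$. By strong approximation again, it vanishes identically. Finally, $G(\A)$ is the product of the image of $\Spin(V)(\A)$ and $H(\A)$, since the split torus of $H(\A)$ realises every idelic spinor norm.
\end{proof}

\subsection{Non-vanishing of $\mc P_X$}

\begin{prop}\label{NonVanishing}
If $\rk(\pi_v)\ge2l$ for all $v$, then $\mc P_X\ne0$ on $\pi$.
\end{prop}

\begin{proof}
For $v\in S$, choose a non-zero $\varphi_v\in\pi_v$ which forces genericity, using Propositions \ref{Finite} and \ref{Real}. For $v\notin S$, let $\varphi_v$ be the spherical vector. By Lemma \ref{Density}, there is $y\in\mc Y$ such that
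\[ \varphi=\otimes_v\,\pi_v(y_v)\varphi_v\qquad(y_v=1\text{ for }v\in S) \]
has a non-zero restriction to $H(\A)$.

The factors of $\varphi$ outside $S$ also force genericity, by Proposition \ref{Auxiliary}. If $y_v\ne1$, we take $W'=W_v\oplus k_vu_{i(v)}$ and $\Lambda'=y_v(\Lambda_v\cap W')$. If $y_v=1$, we take for $\Lambda'$ the orthogonal sum of $\Lambda_v\cap W_v$ and a rank one lattice of norm $-\langle z,z\rangle$.

For $\varphi'\in\pi$, put
\[ \varphi'_m(h)=\int_{[U_m]}\varphi'(uh)\,du,\qquad h\in H(\A). \]
These functions and all their derivatives are bounded, because $\pi$ is cuspidal. Since $U_l=1$, there is a least $m$ with $\varphi_m\ne0$. Choose $h\in H(\A)$ with $\varphi_m(h)\ne0$, and let $\xi$ be the function $h_0\mapsto\varphi_m(h_0h)$ on $[H_m]$. By \eqref{Inclusions} and the minimality of $m$, it is a non-zero element of $L^2_{\mathrm{cusp}}([H_m])$. Let $\sigma$ be an irreducible summand of the closed invariant subspace generated by $\xi$.

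We claim that $\sigma$ is generic at every place. With $\mathrm{pr}_\sigma$ the orthogonal projection onto $\sigma$, define
\[ (T\varphi')(h')=\mathrm{pr}_\sigma\big(h_0\mapsto\varphi'_m(h_0h')\big),\qquad\varphi'\in\pi,\ h'\in H(\A). \]
Then $T$ commutes with right translation by $H(\A)$, and $(T\varphi)(h)\ne0$. Each $T\varphi'$ is smooth, takes values in the smooth vectors of $\sigma$, and satisfies $(T\varphi')(uh_0h')=\sigma(h_0)(T\varphi')(h')$.

Fix a place $v$. Freeze the components of $\varphi'$ and $h'$ away from $v$ at those of $\varphi$ and $h$, and pair with a suitable vector of $\otimes_{w\ne v}\sigma_w$. This gives an $H(k_v)$-map $\pi_v\to\mc C(\sigma_v)$ which does not kill the factor of $\varphi$ at $v$. For a finite $v\in S$, Proposition \ref{Finite} shows that $\sigma_v$ is generic. By Theorem \ref{Arthur}(i), every $\sigma_v$ is then standard. As all factors of $\varphi$ force genericity, the claim follows.

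By Theorem \ref{Arthur}(ii), $\sigma$ has a non-zero Whittaker coefficient. Generic characters are trivial on $Z_X\cap H_m$, so the period over $[Z_X\cap H_m]$ is non-zero on $\sigma$. (For $m=0$ this is trivial.) Composed with convolution by a test function, this period is continuous on $L^2([H_m])$. It is therefore non-zero on some translate of $\xi$. Thus a translate of $\varphi$ has a non-zero integral over $[U_m\,(Z_X\cap H_m)]$. By \eqref{Inclusions}, that integral contains $\mc P_X$ as an inner integral.
\end{proof}

\subsection{The main result}

\begin{thm}\label{MainTheorem}
Let $V$ be a non-degenerate quadratic space of dimension $n\ge3$ over a number field, and let $\pi$ be an irreducible cuspidal automorphic representation of $\SO(V)$. For an integer $l\ge1$ with $2l<n$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\rk(\pi_v)\ge2l$ for every place $v$;
\item[(b)] $V$ has an isotropic subspace $X$ of dimension $l$, and $\mc P_X\neq0$ on $\pi$;
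\item[(c)] $\pi$ has a non-zero Fourier coefficient associated to a nilpotent orbit of rank exactly $2l$.
\end{enumerate}
In particular, $\rk(\pi)=\min_v\rk(\pi_v)$.
\end{thm}

\begin{proof}
Assume (a). By Lemma \ref{ChainLemma}(i), $V$ has Witt index at least $l$ over every $k_v$, and hence over $k$ by the Hasse--Minkowski theorem. Proposition \ref{NonVanishing} now gives (b). Proposition \ref{Expansion} shows that (b) implies (c), and (F1) shows that (c) implies (a). The last assertion follows from this and (F1), since a nilpotent element has rank less than $n$ and $\mc F_0\neq0$.
\end{proof}

\section{Examples}\label{sec:Examples}

Put $r=n-\min_v\rk(\pi_v)$. By Theorem \ref{MainTheorem}, $\pi$ has a non-zero Fourier coefficient whose partition $\lambda$ has exactly $r$ parts, and none whose partition has fewer.

\subsection{The size of the wave-front set}
The largest part of $\lambda$ is at least $n/r$. Further, the columns $c_i$ of $\lambda$ have length at most $r$, so the centraliser of an element of the orbit has dimension at most $\frac12\sum c_i^2\le rn/2$. The orbit therefore has dimension at least $n(n-1-r)/2$. For bounded $r$ and large $n$, this is asymptotic to the dimension of the whole nilpotent cone.

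\subsection{Rectangular orbits}\label{Rectangular}
Suppose $n=ar$, and that at one place all orbits in $\mc N(\pi_v)$ have parts of size at most $a$. By (F1), every partition occurring for $\pi$ is dominated by $[a^r]$. Since $\lambda$ has $r$ parts, $\lambda=[a^r]$. So $[a^r]$ is the unique maximal partition among the Fourier coefficients of $\pi$.

\subsection{Discrete series at infinity}
Let $k=\Q$, let $V$ have signature $(p,q)$, and suppose that all finite components of $\pi$ are generic. They then have the largest possible rank, so $\rk(\pi)=\rk(\pi_\infty)$.

If $\pi_\infty$ is a discrete series, this can be read off from its Harish-Chandra parameter. The parameter orders a basis of $V_\C$ consisting of weight vectors for a compact Cartan subgroup, each lying in $V_\C^+$ or $V_\C^-$. This gives a palindromic sequence of $n$ signs. Let $M$ and $M'$ be the largest and smallest of its partial sums, the empty sum included, so that $M+M'=p-q$.

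The variety $\AV(\pi_\infty)$ is the $K_\C$-saturation of the span of the non-compact positive root vectors. This span consists of all maps $V^+_\C\to V^-_\C$ which send each basis vector into the span of the earlier ones. A general such map has rank $p-M$. Hence
\[ r=n-2(p-M)=M-M'. \]
So the least number of parts in a Fourier coefficient of $\pi$ is the width of the walk traced out by the signs.

For instance, let $a$ be odd, and let the sequence consist of $a$ blocks of length $r$ with alternating signs. Then $x^a=0$ for all $x\in\AV(\pi_\infty)$, and Section \ref{Rectangular} shows that the maximal partition of $\pi$ is $[a^r]$. The case $r=1$ is that of the generic discrete series.

\subsection{Theta lifts}
Let $\tau$ be a cuspidal representation of $\Sp_{2d}$, or of its metaplectic cover if $n$ is odd. Suppose that its theta lift to $\SO(V)$ is cuspidal, and let $\pi$ be an irreducible summand of the lift. By Wang's computation \cite[Proposition 3.2 and Lemma 4.4]{W}, the orbit with partition $\lambda$ lies in the image of the moment map, and $\tau$ has a non-zero Fourier coefficient whose partition is obtained from $\lambda$ by deleting the first column and adding parts equal to $1$. In particular, if every $\pi_v$ has rank at least $2d$, then $r=n-2d$ and no parts are added. In that case $\tau$ has a non-zero Fourier coefficient with at most $n-2d$ parts.

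\end{document}
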